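\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title[Finiteness: affine Toda system and harmonic maps]{Affine Toda system, minimal surfaces and harmonic maps: finiteness and discreteness of the total mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The affine Toda system is the structure equation of superconformal harmonic maps, and its total mass measures their energy. Blow-up analysis describes the limit of the mass along a bubbling sequence, but it does not say whether infinitely many different masses can accumulate at that limit. We show that they cannot once the monodromy is fixed and has finite order at the singular sources. This follows from two theorems on an arbitrary closed locally symmetric manifold $N$. First, the branched minimal surfaces in $N$ of given genus and bounded area form finitely many deformation classes, so they have finitely many areas. Second, the energy spectrum of harmonic maps from any closed Riemann surface into $N$ is discrete, which answers a question of Simon and Lin for these targets. The areas of closed surfaces of given genus and mean curvature one in $\R^3$ are discrete as well. Arbitrary bubble trees and degenerations of the conformal structure are allowed. The main step uses loop groups to show that the Dirichlet-to-Neumann map of a neck of length $T$ is analytic in $1/T$ and $Te^{-T}$.
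\end{abstract}
\maketitle

\section{Introduction and main results}

Toda systems connect integrable field theory, the geometry of surfaces and nonlinear elliptic equations. On a closed Riemann surface $M$, the affine system of type $\mathbf A_n^{(1)}$ is an equation for $n+1$ conformal metrics $e^{u_i}|dz|^2$. In a local coordinate it reads
\begin{equation}\label{toda}
\Delta u_i+2e^{u_i}-e^{u_{i-1}}-e^{u_{i+1}}=4\pi\sum_{p\in\mathcal S}\alpha_{p,i}\delta_p,\qquad i\in\mathbb Z/(n+1)\mathbb Z,
\end{equation}
where $\mathcal S\subset M$ is finite and $\alpha_{p,i}>-1$. The \emph{total mass} of a solution is the vector $\bm\rho$ with entries $\rho_i=\int_Me^{u_i}\,dx\,dy$.

The system comes from harmonic maps into $\mathbb{CP}^n$, see \cite{BPW}. Such a map $\phi_0$ generates a sequence of harmonic maps $\phi_i=[f_i]$ through
\[
\partial_zf_i=f_{i+1}+(\partial_z\log|f_i|^2)f_i,\qquad \partial_{\bar z}f_i=-\frac{|f_i|^2}{|f_{i-1}|^2}f_{i-1}.
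\]
It is called \emph{superconformal} if $\phi_0,\dots,\phi_n$ are mutually orthogonal and $\phi_{i+n+1}=\phi_i$. In that case $e^{u_i}=4|f_i|^2/|f_{i-1}|^2$ solves \eqref{toda}. Let $E(\phi)=\frac12\int|d\phi|^2$ be the energy, and let $\omega$ be the K\"ahler form of the Fubini--Study metric of holomorphic sectional curvature $4$. Then
\begin{equation}\label{mass}
E(\phi_i)=\tfrac14(\rho_{i+1}+\rho_i),\qquad \int_M\phi_i^*\omega=\tfrac14(\rho_{i+1}-\rho_i).
\end{equation}
For $n\ge2$ the maps $\phi_i$ are minimal surfaces and the energy is their area. For $n=1$ one obtains the sinh-Gordon equation, which governs minimal surfaces in $S^3$ and surfaces of constant mean curvature in $\R^3$ \cite{Hit,PS,Wen}.

A bound on the mass does not give compactness. The study of this failure began with Brezis--Merle \cite{BM} and Li--Shafrir \cite{LS} for the Liouville equation. It was carried on by Jost--Wang--Ye--Zhou \cite{JWYZ} for the sinh-Gordon equation, and by Lin--Wei--Yang--Zhang \cite{LWYZ} and Lin--Yang--Zhong \cite{LYZ} for Toda systems of finite type. After the work \cite{CWYZ} on type $\mathbf B_2^{(1)}$, Cui--Nie--Yang \cite{CNY} expressed the local masses of the affine $\mathbf A$ and $\mathbf C^t$ systems through the affine Weyl group. They deduced a priori bounds when the masses avoid a critical set. Recent progress in finite type includes Nie's exact list of local masses \cite{Nie} and the $SU(3)$ degree formula of Lee--Li--Wei--Yang--Zhang \cite{LLWYZ}.

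Quantization theorems concern the \emph{limit} of the masses $\bm\rho^k$ along a blow-up sequence. For mean field equations, $\bm\rho^k$ is in general different from its limit \cite{CL}. One is led to ask whether this can happen for solutions which come from closed surfaces. Can infinitely many minimal surfaces of the same genus, with different areas, accumulate at a bubble tree? For harmonic maps into a real analytic manifold, the question whether the set of energies is discrete goes back to Simon and Lin; see \cite{Lin} and the introductions of \cite{Ru1,Ru2}.

The answer is known in several situations. For two-spheres in $S^n$ and in $U(n)$, the energy is quantized by the theorems of Calabi \cite{Cal} and Valli \cite{Val}. Along a smoothly convergent sequence, the energy is eventually constant by the \L ojasiewicz--Simon inequality \cite{Sim}. Together with the compactness theorem of Choi--Schoen \cite{CS}, this settles the case of embedded minimal surfaces in $S^3$. In the presence of bubbling, the closest results are those of Malchiodi--Rupflin--Sharp \cite{MRS} and Rupflin \cite{Ru1,Ru2}. They treat the simplest bubble trees and the lowest energy levels, and Rupflin allows general analytic targets. We know of no earlier result in arbitrary genus that covers all bubble trees, or degenerating conformal structures, even when the target is a round sphere.

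Our purpose is to answer the question for all locally symmetric targets. A \emph{minimal surface} will mean a nonconstant weakly conformal harmonic map from a closed Riemann surface. Thus self-intersections, branch points and multiple covers are allowed. A \emph{deformation} is a $C^1$ one-parameter family of smooth maps and complex structures on a fixed closed surface. Two members of a class of maps lie in the same \emph{deformation class} if they are related by finitely many reparametrizations and deformations within that class.

\begin{theorem}\label{th1}
Let $N$ be a closed locally symmetric Riemannian manifold, let $g\ge0$ and $\Lambda>0$. The minimal surfaces in $N$ of genus $g$ and area at most $\Lambda$ form finitely many deformation classes. In particular, they have only finitely many different areas.
\end{theorem}

\begin{rmk}
The theorem applies to $S^n$, $\mathbb{CP}^n$, compact Lie groups, flat tori and closed hyperbolic manifolds. In the last case the Gauss--Bonnet formula bounds the area by $4\pi(g-1)$, so there are finitely many classes in each genus. In every case only finitely many of the surfaces in the theorem are rigid up to isometries, so the rigid ones form a compact family.
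\end{rmk}

For a fixed conformal structure we have the following statement.

\begin{theorem}\label{th2}
Let $N$ be a closed locally symmetric Riemannian manifold, let $M$ be a closed Riemann surface and $\Lambda>0$. The space of harmonic maps $M\to N$ of energy at most $\Lambda$ has finitely many path components, and the energy takes finitely many values on it. The same holds for the harmonic maps $\widetilde M\to N$ which are equivariant under a given homomorphism $\chi:\pi_1(M)\to\mathrm{Isom}(N)$, the energy being taken over a fundamental domain.
\end{theorem}

\begin{rmk}
The genus must be fixed in Theorem \ref{th1}, since the areas of the Lawson surfaces $\xi_{1,g}\subset S^3$ tend to $8\pi$ from below, see \cite{HHT}. Both theorems fail for general smooth targets. Indeed, in $S^1\times S^2$ with the metric $ds^2+f(s)g_{S^2}$, each critical point of $f$ gives a minimal sphere of area $4\pi f(s)$. We do not settle the case of general real analytic targets.
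\end{rmk}

Let us describe the difficulty. Near a smooth limit, the solutions form a finite dimensional analytic set, and such a set is locally connected. Near a bubble tree, the domain contains cylinders whose lengths $T$ tend to infinity at unrelated rates. An asymptotic expansion in these lengths does not prevent solutions from accumulating, however many terms it has. What is needed is a convergent expansion. Theorem \ref{neck} provides one: the Dirichlet-to-Neumann map of a cylinder is an analytic function of the boundary values and of
\[
\sigma=1/T,\qquad \tau=Te^{-T},
\]
in a full neighborhood of $\sigma=\tau=0$. The solutions near any bubble tree are then described by analytic functions and the real exponential. A theorem of van den Dries and Miller \cite{DM} shows that such a set has finitely many components.

The proof of Theorem \ref{neck} rests on the zero curvature form of the harmonic map equation \cite{Uhl}, and on the construction of solutions by loop group factorization due to Krichever \cite{Kri} and Dorfmeister--Pedit--Wu \cite{DPW}. Traizet \cite{Tra} combined that construction with the opening of nodes and the implicit function theorem to build examples, and parameters of the form $t\log t$ appear in his work; see also \cite{HHT}. Here we use it to describe all small solutions on a neck.

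We now return to the affine Toda system.

\begin{theorem}\label{th3}
Let $\Lambda>0$. In each of the following families of solutions of \eqref{toda}, the total mass takes only finitely many values with $\sum_i\rho_i\le\Lambda$.
\begin{enumerate}
\item[(a)] The solutions generated by $\chi$-equivariant superconformal harmonic maps on the universal cover of $M\setminus\mathcal S$. Here $M$, $\mathcal S$ and $\chi:\pi_1(M\setminus\mathcal S)\to PU(n+1)$ are fixed, and $\chi$ has finite order around each point of $\mathcal S$.
\item[(b)] The solutions generated by superconformal harmonic maps $M\to\mathbb{CP}^n$, $n\ge2$. Here only the genus of $M$ is fixed, while the conformal structure and the singular sources are arbitrary.
\end{enumerate}
\end{theorem}

Thus, in these families, a convergent sequence $\bm\rho^k$ is equal to its limit for large $k$, whether or not the solutions blow up. Some restriction on the monodromy is necessary, as the constant solutions on a torus show. Our last result concerns the closed surfaces described by the sinh-Gordon equation, such as the Wente tori.

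\begin{theorem}\label{th4}
For $g\ge0$ and $\Lambda>0$, the closed oriented immersed surfaces in $\R^3$ of genus $g$, mean curvature $1$ and area at most $\Lambda$ have only finitely many different areas.
\end{theorem}

The plan of the article is the following. Section \ref{s2} contains the bubbling analysis. In Section \ref{s3} we study harmonic maps on long cylinders by means of loop groups. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{s4}, and Theorems \ref{th3} and \ref{th4} in Section \ref{s5}.

We close with some notation. Closed manifolds are connected. A locally symmetric metric is real analytic, and we fix an analytic isometric embedding $N\subset\R^d$ \cite{GJ}. We write $\pi_N$ for the nearest point projection onto $N$ and $P_q$ for the orthogonal projection onto $T_qN$. We set $S^1=\R/2\pi\mathbb Z$ and $C_T=[0,T]\times S^1$, with coordinate $\zeta=x+\ii y$ and $*dx=dy$. The operator $|\partial_y|$ multiplies $e^{\ii jy}$ by $|j|$. Subsequences are not relabeled.

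\section{Bubbling analysis and neck estimate}\label{s2}

We treat three classes of harmonic maps $\phi:\Sigma\to N$ together. In each of them $N$ is closed and locally symmetric, and $\Sigma$ ranges over the closed Riemann surfaces of genus $g$.

\smallskip
\noindent\textbf{(I).} The map $\phi$ is weakly conformal.

\noindent\textbf{(II).} The target is a flat bundle $N=(\widetilde M\times N_0)/\pi_1(M)$ with projection $\mathrm{pr}:N\to M$, and $\mathrm{pr}\circ\phi$ is biholomorphic. Here $M$ carries a conformal metric of constant curvature, $N_0$ is closed and locally symmetric, and $\pi_1(M)$ acts on $N_0$ by isometries.

\noindent\textbf{(III).} The target is $N=S^2\subset\R^3$, and the closed form $\phi\times*d\phi$ is exact.

\begin{lemma}\label{const}
In each of the three classes, the energy is constant along deformations.
\end{lemma}

\begin{proof}
In class (I), the energy is stationary with respect to both the map and the complex structure. In class (II), the maps $\phi\circ(\mathrm{pr}\circ\phi)^{-1}$ form a $C^1$ family of harmonic maps on the fixed surface $M$, and they have the same energies as the maps $\phi$.

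In class (III), define $X:\Sigma\to\R^3$, vanishing at a base point, by
\begin{equation}\label{gauss}
2\,dX=-d\phi-\phi\times*d\phi .
\end{equation}
Then $2X_x=\phi\times\phi_y-\phi_x$ and $X_y=\phi\times X_x$, so $X$ is weakly conformal. Using $\Delta\phi=-|\nabla\phi|^2\phi$, we find
\[
4|X_x|^2=|\nabla\phi|^2+2\phi\cdot(\phi_x\times\phi_y),\qquad \Delta X=2X_x\times X_y .
\]
Hence
\begin{equation}\label{area}
\mathrm{Area}(X)=\tfrac12E(\phi)+2\pi\deg\phi .
\end{equation}
The functional $\frac12\int|\nabla X|^2+\frac23\int X\cdot(X_x\times X_y)$ is stationary with respect to both $X$ and the complex structure, so it is constant along a deformation. Multiplying the equation for $X$ by $X$ and integrating shows that its value is $\frac13\mathrm{Area}(X)$. The degree is also constant, and \eqref{area} gives the assertion.
\end{proof}

We recall the plumbing coordinates on the Deligne--Mumford space, see \cite{Wol}. Let $\Sigma_0$ be a stable pointed curve. At each node $e$ choose coordinate disks $\{|z_e|\le1\}$ and $\{|w_e|\le1\}$ on the two branches, disjoint from the other disks and from the marked points. There are finitely many smooth Beltrami differentials $\mu_a$, supported outside these disks, with the following property. Every pointed curve near $\Sigma_0$ is isomorphic to a curve $\Sigma(s,t)$ with $(s,t)$ small. This curve is obtained by deforming the complex structure by $\sum_as_a\mu_a$ and replacing each pair of disks by
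\[
\{z_ew_e=t_e,\ |z_e|\le1,\ |w_e|\le1\}.
\]
We give $\Sigma(s,t)$ a conformal metric which equals $|dz_e/z_e|^2$ on these annuli, and which is independent of $t$ and analytic in $s$ outside them. For $0<\delta<1$, the part $\{|z_e|\le\delta,\ |w_e|\le\delta\}$ of an annulus is called the \emph{$\delta$-neck} at $e$.

The following selection procedure is standard, see \cite{SU,Par,CT}.

\begin{proposition}\label{select}
Let $\phi^k:\Sigma_k\to N$ be harmonic maps from closed Riemann surfaces of genus $g$, with $E(\phi^k)\le\Lambda$. Along a subsequence, one can mark points on $\Sigma_k$ so that $\Sigma_k=\Sigma(s^k,t^k)$ for some stable curve $\Sigma_0$, with $(s^k,t^k)\to0$, and the following hold.
\begin{enumerate}
\item The maps $\phi^k$ converge smoothly on compact subsets of $\Sigma_0\setminus\{\text{nodes}\}$. The limit $\phi^0$ extends smoothly to the normalization of $\Sigma_0$.
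\item The supremum $\varepsilon_k(\delta)$ of $|d\phi^k|$ on the $\delta$-necks satisfies $\lim_{\delta\to0}\limsup_{k\to\infty}\varepsilon_k(\delta)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two results of \cite{SU}. Isolated singularities of harmonic maps of finite energy are removable, and nonconstant harmonic spheres in $N$ have energy at least some $\varepsilon_0>0$.

Mark three points on each $\Sigma_k$ and pass to a convergent sequence of pointed curves. If $\max|d\phi^k|\to\infty$, rescaling at a maximum point produces a nonconstant harmonic sphere. In this case we mark two more points, which converge to distinct points of the rescaled plane. If $\max|d\phi^k|$ is bounded but (2) fails, there are points in a neck, at distances tending to infinity from both ends, where $|d\phi^k|\ge c>0$. Translation along the neck produces a nonconstant harmonic map of finite energy on $\R\times S^1$, hence again a harmonic sphere. In this case we mark these points.

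In both cases, a limit of the new pointed curves contains the old components and a further sphere on which the weak limit of $\phi^k$ is nonconstant. The energies of the weak limits on the components add up to at most $\Lambda$. So the procedure stops after at most $\Lambda/\varepsilon_0$ steps. At that stage (2) holds and $|d\phi^k|$ is bounded. Elliptic estimates and the removal of singularities give (1).
\end{proof}

The next lemma follows the usual argument with the angular energy, as in \cite{Par}.

\begin{lemma}\label{noneck}
Suppose in addition that all $\phi^k$ belong to one of the classes \emph{(I)--(III)}. For small $\delta$ and large $k$, the image of each $\delta$-neck has diameter at most $C\varepsilon_k(\delta)$, with $C$ independent of $k$ and $\delta$. In particular, $\phi^0$ takes the same value $q_e$ on the two branches of each node $e$.
\end{lemma}

\begin{proof}
Identify the neck with $C_T$, and write $\phi=\phi^k$ and $\varepsilon=\varepsilon_k(\delta)$. Set $W(x)=\int_{S^1}|\phi_y|^2dy$. The vector $\Delta\phi$ is normal to $N$ and has size $O(\varepsilon^2)$, while the normal part of $\phi_{yy}$ is $O(|\phi_y|^2)$. By Wirtinger's inequality,
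\[
W''=2\int_{S^1}\big(|\phi_{xy}|^2+|\phi_{yy}|^2-\phi_{yy}\cdot\Delta\phi\big)dy\ge(2-C\varepsilon^2)W\ge W .
\]
The maximum principle gives $W\le2\pi\varepsilon^2(e^{-x}+e^{x-T})$.

Let $\bar\phi(x)$ be the mean of $\phi$ over $\{x\}\times S^1$. We claim that $|\bar\phi'|\le CW^{1/2}$. In class (I) this follows from $|\phi_x|=|\phi_y|$.

In class (II), the Hopf differential of $\phi$ is the pullback by $v=\mathrm{pr}\circ\phi$ of a holomorphic quadratic differential on $M$ with $L^1$ norm at most $C\Lambda$. Such differentials are uniformly bounded. Since $v$ is conformal, we get $|\phi_x|^2\le|\phi_y|^2+C|v_y|^2\le C|\phi_y|^2$.

In class (III), we have $\int_{S^1}\phi\times\phi_x\,dy=0$ and $\phi_x=(\phi\times\phi_x)\times\phi$. Therefore
\[
2\pi|\bar\phi'|=\Big|\int_{S^1}(\phi\times\phi_x)\times(\phi-\bar\phi)\,dy\Big|\le C\varepsilon W^{1/2}.
\]

This proves the claim. Hence $\int_0^T|\bar\phi'|\,dx\le C\varepsilon$. Since also $|\phi-\bar\phi|\le C\varepsilon$, the lemma follows.
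\end{proof}

\section{Harmonic maps on long cylinders and the loop group representation}\label{s3}

This section is devoted to the following theorem. It is the only place where the symmetry of $N$ is used.

\begin{theorem}\label{neck}
Let $q\in N$. There are a geodesic ball $B$ centered at $q$, a neighborhood $\mathcal O$ of the constant pair $(q,q)$ in $H^{5/2}(S^1;\R^d)^2$, numbers $\eta,T_0>0$, and a real analytic map
\[
\N:\mathcal O\times(-\eta,\eta)^2\longrightarrow H^{3/2}(S^1;\R^d)^2
\]
with the following properties.
\begin{enumerate}
\item If $T\ge T_0$ and $f\in\mathcal O$ takes values in $N$, there is exactly one harmonic map $\phi_{f,T}\in C^1(C_T;B)$ with boundary values $f$. It depends smoothly on $(f,T)$, and
\[
\big(\partial_x\phi_{f,T}|_{x=0},\,-\partial_x\phi_{f,T}|_{x=T}\big)=\N(f,\,1/T,\,Te^{-T}).
\]
\item At $f=(q,q)$ and $\sigma=\tau=0$, the derivative of $\N(f,\sigma,\tau)$ in $f$ acts as $-|\partial_y|P_q$ on each of the two circles.
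\item If $N=S^2$, the integral of $\phi_{f,T}\times*d\phi_{f,T}$ over $[0,T]\times\{0\}$ is also the value at $(f,1/T,Te^{-T})$ of a real analytic function on $\mathcal O\times(-\eta,\eta)^2$.
\end{enumerate}
\end{theorem}

In (1), smooth dependence refers to the $C^1$ norm, after cylinders of nearby lengths are identified by diffeomorphisms which are translations near the two ends.

We first solve the matrix equation
\begin{equation}\label{chiral}
d*(U^{-1}dU)=0,\qquad U:C_T\to GL,
\end{equation}
where $GL$ is the group of invertible elements of a full complex matrix algebra $\mathfrak m$.

\subsection{The loop group representation}
Let $\A$ be the space of $H^2$ maps from the circle $\{|\lambda|=1\}$ to $\mathfrak m$. It is a Hilbert space and a Banach algebra, and the value and first derivative at a point are bounded operators on it. Let $\A_{\ge j}$ and $\A_{\le j}$ consist of the loops whose Fourier series contain only the indicated powers of $\lambda$. Let $\Pi_{\ge j}$ and $\Pi_{\le j}$ be the corresponding projections.

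By the inverse function theorem, every $G\in\A$ near $1$ has a unique factorization
\[
G=G_-G_+^{-1},\qquad G_-\in1+\A_{\le-1},\quad G_+\in\A_{\ge0},
\]
with $G_\pm$ near $1$, and the factors are holomorphic in $G$. For small $\psi,\tilde\psi,L\in\A$ define
\begin{equation}\label{theta}
G=(1+\tilde\psi)^{-1}e^{2L}(1+\psi),\qquad K=(1+\psi)G_+,\qquad \Theta(\psi,\tilde\psi,L)=K(-1)K(1)^{-1},
\end{equation}
where $K(\pm1)$ are the values at $\lambda=\pm1$. For $s>1/2$, the space $H^s(S^1;\A)$ is again a Banach algebra on which the projections are bounded. Thus the same formulas, applied pointwise, define holomorphic maps near the origin of $H^s(S^1;\A)^3$.

\begin{lemma}\label{dpw}
Let $R\in\A$ satisfy $R(1)=R(-1)=0$. Let $\psi:C_T\to\A$ be holomorphic and $\tilde\psi:C_T\to\A$ antiholomorphic. Assume that $\psi$, $\tilde\psi$ and $TR$ are uniformly small, and that
\begin{equation}\label{horiz}
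(1+\psi)^{-1}\big(\partial_\zeta\psi+R(1+\psi)\big)\in\A_{\ge-1},\qquad
(1+\tilde\psi)^{-1}\big(\partial_{\bar\zeta}\tilde\psi-R(1+\tilde\psi)\big)\in\A_{\le1}.
\end{equation}
Then $U=\Theta(\psi,\tilde\psi,xR)$ solves \eqref{chiral}. Moreover, with a prime denoting $\partial_\lambda$,
\begin{equation}\label{sym}
*(U^{-1}dU)=-2\ii\,d\big(\zeta R'(1)+K'(1)K(1)^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
On the universal cover of $C_T$ put $F=e^{\zeta R}(1+\psi)$ and $\tilde F=e^{-\bar\zeta R}(1+\tilde\psi)$. The two expressions in \eqref{horiz} are $F^{-1}\partial_\zeta F$ and $\tilde F^{-1}\partial_{\bar\zeta}\tilde F$. Also $\tilde F^{-1}F$ is the loop $G$ in \eqref{theta} with $L=xR$. Hence
\[
\Phi:=e^{\zeta R}K=FG_+=\tilde FG_- .
\]
The expression $FG_+$ shows that $\Phi^{-1}\partial_\zeta\Phi\in\A_{\ge-1}$ and $\Phi^{-1}\partial_{\bar\zeta}\Phi\in\A_{\ge0}$. The expression $\tilde FG_-$ shows that $\Phi^{-1}\partial_\zeta\Phi\in\A_{\le0}$ and $\Phi^{-1}\partial_{\bar\zeta}\Phi\in\A_{\le1}$. Therefore $\hat\Phi=\Phi\,\Phi(1)^{-1}$ satisfies
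\begin{equation}\label{ext}
\hat\Phi^{-1}d\hat\Phi=(1-\lambda^{-1})A\,d\zeta+(1-\lambda)\tilde A\,d\bar\zeta
\end{equation}
with $A$ and $\tilde A$ independent of $\lambda$. The coefficients of $\lambda^{-1}$ and $\lambda$ in the Maurer--Cartan equation give
\[
\partial_{\bar\zeta}A=[A,\tilde A]=-\partial_\zeta\tilde A .
\]
Since $R(\pm1)=0$, we have $\hat\Phi(-1)=U$. So $U^{-1}dU=2A\,d\zeta+2\tilde A\,d\bar\zeta$, and \eqref{chiral} follows. Differentiating \eqref{ext} at $\lambda=1$ gives $d\hat\Phi'(1)=A\,d\zeta-\tilde A\,d\bar\zeta$, which is \eqref{sym}.
\end{proof}

\subsection{Solution of the equations \eqref{horiz}}
Put $z=e^{-\zeta}$, $w=e^{\zeta-T}$ and $t=e^{-T}$, so that $zw=t$. Every holomorphic function on $C_T$ can be written uniquely as
\[
c+a(z)+b(w),\qquad a(z)=\sum_{j\ge1}a_jz^j,\quad b(w)=\sum_{j\ge1}b_jw^j .
\]
Let $\B^s$ be the Hilbert space of triples $(c,a,b)$ with coefficients in $\A$ and
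\[
\|c\|^2+\sum_{j\ge1}j^{2s}\big(\|a_j\|^2+\|b_j\|^2\big)<\infty,
\]
and let $\B^s_0$ be the subspace $c=0$. These spaces do not depend on $T$. The operator $\partial_\zeta$ becomes
\[
D(c,a,b)=(0,-z\partial_za,\,w\partial_wb),
\]
which is an isomorphism $\B_0^{5/2}\to\B_0^{3/2}$. Antiholomorphic functions are described by the same triples, with $(\bar z,\bar w)$ in place of $(z,w)$.

The two boundary traces of a triple are
\[
\tr_0(c,a,b)=c+a(z)+b(t/z)\ \text{ on }|z|=1,\qquad \tr_1(c,a,b)=c+a(t/w)+b(w)\ \text{ on }|w|=1 .
\]
These formulas define bounded operators $\B^s\to H^s(S^1;\A)$ which are holomorphic in the complex variable $t$ for $|t|<1/2$, including $t=0$. Conversely, to a pair of functions on the two circles we assign a triple. It consists of the mean of the first function, the positive powers of $z$ in the first, and the positive powers of $w$ in the second. This is a bounded operator independent of $t$. For $t=e^{-T}$ it recovers a holomorphic function on $C_T$ from its traces.

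Let $\psi,\tilde\psi\in\B^{5/2}_0$ and $R\in\A$ be small. Form the expressions in \eqref{horiz} on the two boundary circles and pass back to triples. In this sense we define
\[
\mathcal P=\Pi_{\le-2}\big[(1+\psi)^{-1}(D\psi+R(1+\psi))\big],\qquad
\tilde{\mathcal P}=\Pi_{\ge2}\big[(1+\tilde\psi)^{-1}(D\tilde\psi-R(1+\tilde\psi))\big].
\]
These are holomorphic functions of $(\psi,\tilde\psi,R,t)$ with values in $\B^{3/2}$. For $t=e^{-T}$, the conditions \eqref{horiz} are equivalent to $\mathcal P=\tilde{\mathcal P}=0$.

We look for solutions of the form
\[
\psi=\lambda^{-1}p+\psi_-,\qquad \tilde\psi=\lambda\tilde p+\psi_+,\qquad R=R_-+r\lambda^{-1}+r_0+r_1\lambda+R_+ .
\]
Here $p,\tilde p\in\B^{5/2}_0$ and $r\in\mathfrak m$ are independent of $\lambda$. The unknowns $\psi_-,R_-$ take values in $\A_{\le-2}$, and $\psi_+,R_+$ take values in $\A_{\ge2}$. The matrices $r_0,r_1$ are the linear functions of $(r,R_-,R_+)$ determined by $R(\pm1)=0$.

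\begin{lemma}\label{ift}
Near the origin, the equations $\mathcal P=\tilde{\mathcal P}=0$ determine $\psi_\pm$ and $R_\pm$ as holomorphic functions of $(p,\tilde p,r,t)$. These functions vanish when $p=\tilde p=r=0$, and their differentials vanish at the origin. Moreover
\begin{equation}\label{van}
R(p,\tilde p,0,0)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The differential of $(\mathcal P,\tilde{\mathcal P})$ at the origin is $(D\psi_-+R_-,\,D\psi_+-R_+)$. It does not involve $(p,\tilde p,r,t)$. It is an isomorphism from the unknowns onto $\Pi_{\le-2}\B^{3/2}\times\Pi_{\ge2}\B^{3/2}$, because $R_\pm$ account for the $c$-components and $D\psi_\pm$ for the others. Also $\psi=\tilde\psi=R=0$ is a solution for every $t$. The implicit function theorem gives all assertions except \eqref{van}.

Now let $t=0$ and $R=0$, and write $\psi=(0,a,b)$. On the circle $|z|=1$,
\[
(1+\psi)^{-1}D\psi=-(1+a(z))^{-1}z\partial_za(z)
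\]
is a power series in $z$ without constant term. So the $c$-component of $\mathcal P$ vanishes identically, and the same is true of $\tilde{\mathcal P}$. Since $D$ is an isomorphism, the remaining equations can be solved for $\psi_\pm$ in terms of $(p,\tilde p)$. This gives a small solution with $t=0$ and $R=0$, and uniqueness yields \eqref{van}.
\end{proof}

Lemma \ref{dpw} involves the product $TR$, and \eqref{van} is what allows us to control it. Introduce a matrix $\ell$ and independent complex variables $\sigma,\tau$, and substitute
\begin{equation}\label{subst}
r=\sigma\ell,\qquad t=\sigma\tau .
\end{equation}
By \eqref{van} we have $R=\sigma L$, where
\begin{equation}\label{L}
L=\int_0^1\big(\partial_rR\cdot\ell+\tau\,\partial_tR\big)(p,\tilde p,\vartheta\sigma\ell,\vartheta\sigma\tau)\,d\vartheta .
\end{equation}
The function $L$ is holomorphic in $(p,\tilde p,\ell,\sigma,\tau)$ near the origin. It vanishes for $p=\tilde p=\ell=0$, and its linear part is $(\lambda^{-1}-\lambda)\ell$. For $\sigma=1/T$ and $\tau=Te^{-T}$ we have $t=e^{-T}$ and $TR=L$.

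\subsection{Proof of Theorem \ref{neck}}
We proceed in three steps.

\medskip
\noindent\textbf{Step 1.} We solve the Dirichlet problem for \eqref{chiral}. Let $\psi,\tilde\psi,R,L$ be given by Lemma \ref{ift}, \eqref{subst} and \eqref{L}, and let $h\in\mathfrak m$. Define
\[
\mathcal D(h,p,\tilde p,\ell,\sigma,\tau)=\big(e^h\Theta(\tr_0\psi,\tr_0\tilde\psi,0),\ e^h\Theta(\tr_1\psi,\tr_1\tilde\psi,L)\big).
\]
This is a holomorphic map into $H^{5/2}(S^1;\mathfrak m)^2$. When $(\sigma,\tau)=(1/T,Te^{-T})$, it gives the boundary values of
\begin{equation}\label{U}
U=e^h\,\Theta(\psi,\tilde\psi,xR),
\end{equation}
which solves \eqref{chiral} by Lemma \ref{dpw}.

To first order at the origin, $K=1+\psi+\tilde\psi-2\Pi_{\ge0}L$ in \eqref{theta}. Write $p=(0,a,b)$ and $\tilde p=(0,\tilde a,\tilde b)$. The linear part of $\mathcal D$ is then
\begin{equation}\label{lin}
\big(h-2a(e^{-\ii y})-2\tilde a(e^{\ii y}),\quad h-4\ell-2b(e^{\ii y})-2\tilde b(e^{-\ii y})\big).
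\end{equation}
This is an isomorphism from the variables $(h,p,\tilde p,\ell)$ onto $H^{5/2}(S^1;\mathfrak m)^2$. Hence the equation $\mathcal D=\hat f$ determines $(h,p,\tilde p,\ell)$ as a holomorphic function of $(\hat f,\sigma,\tau)$ near $((1,1),0,0)$. This function vanishes when $\hat f=(1,1)$.

Let $\varepsilon=\|\hat f-(1,1)\|_{H^{5/2}}$ be small and let $T$ be large. Then \eqref{U} is a solution in $C^1(C_T)$ with boundary values $\hat f$, and it depends smoothly on $(\hat f,T)$. The norms of $h,\psi,\tilde\psi,L$ are $O(\varepsilon)$, and the norm of $\B^{5/2}$ controls $\sum_jj(\|a_j\|+\|b_j\|)$. Therefore
\begin{equation}\label{est}
|U-1|\le C\varepsilon,\qquad |\nabla U|\le C\varepsilon\big(e^{-x}+e^{x-T}+T^{-1}\big)\le\frac{C\varepsilon}{\min(x,T-x)},
\end{equation}
with $C$ independent of $T$.

\medskip
\noindent\textbf{Step 2.} We compute the normal derivatives. From \eqref{U},
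\[
\partial_xU=e^h\,d\Theta(\psi,\tilde\psi,xR)\,[D\psi,D\tilde\psi,\sigma L].
\]
On the two boundary circles $xR$ equals $0$ and $L$. Since $\Theta$ is holomorphic on $H^{3/2}(S^1;\A)^3$, the boundary values of $\partial_xU$ are given by holomorphic functions of $(\hat f,\sigma,\tau)$ with values in $H^{3/2}$. By \eqref{lin} and the definition of $D$, the linear part of the pair of inward derivatives is $-|\partial_y|$ applied to the boundary values.

By \eqref{sym}, the integral of $*(U^{-1}dU)$ over $[0,T]\times\{0\}$ equals
\begin{equation}\label{per}
-2\ii\Big(L'(1)+\big[K'(1)K(1)^{-1}\big]_{\zeta=0}^{\zeta=T}\Big).
\end{equation}
This too is a holomorphic function of $(\hat f,\sigma,\tau)$.

\medskip
\noindent\textbf{Step 3.} We pass from $GL$ to $N$. A neighborhood of $q$ is isometric to a neighborhood of the base point in a symmetric space $\mathbf G/\mathbf H$, with involution $\theta$. By Ado's theorem, $\mathbf G$ is locally a subgroup of some $GL$. The Cartan map $\iota(\mathbf g\mathbf H)=\mathbf g\,\theta(\mathbf g)^{-1}$ is an analytic embedding near $q$, with $\iota(q)=1$. It sends a geodesic $s\mapsto\mathbf ge^{sY}\mathbf H$ to the curve $\mathbf ge^{2sY}\theta(\mathbf g)^{-1}$.

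So $\iota$ is totally geodesic for the torsion-free connection on $GL$ whose geodesic equation is $\ddot U=\dot UU^{-1}\dot U$. The harmonic map equation of this connection is \eqref{chiral}. Hence a map $\phi$ with values near $q$ is harmonic if and only if $\iota\circ\phi$ solves \eqref{chiral}. For $N=S^2$, viewed as the imaginary unit quaternions in $SU(2)$, we use instead the totally geodesic embedding $\iota(\phi)=q^{-1}\phi$. For this choice $U^{-1}dU=-\phi\times d\phi$.

Choose real analytic coordinates $(u,v)$ on $GL$ near $1$ in which the image of $\iota$ is $\{v=0\}$. Let $f$ take values in $N$, and let $U$ be the solution from Step 1 with $\hat f=\iota\circ f$. The Christoffel symbols $\Gamma^v_{uu}$ vanish on $\{v=0\}$. Therefore the $v$-component of $U$ satisfies
\[
|\Delta v|\le C\big(|\nabla U||\nabla v|+|\nabla U|^2|v|\big),\qquad v|_{\partial C_T}=0 .
\]
Multiply $\Delta v$ by $v$ and integrate. By \eqref{est} and Hardy's inequality
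\[
\int_{C_T}\frac{|v|^2}{\min(x,T-x)^2}\le4\int_{C_T}|\nabla v|^2,
\]
we obtain $\int|\nabla v|^2\le C\varepsilon\int|\nabla v|^2$, with $C$ independent of $T$. Thus $v=0$ if $\varepsilon$ is small, and $\phi_{f,T}=\iota^{-1}\circ U$ is a harmonic map into $N$.

By the theorem of J\"ager and Kaul \cite{JK}, two harmonic maps into a sufficiently small geodesic ball $B$ coincide if they have the same boundary values. The admissible radius depends only on $N$. By \eqref{est}, $\phi_{f,T}$ takes values in $B$ once $\mathcal O$ is small enough.

Finally, put $\varpi(u,v)=\iota^{-1}(u,0)\in\R^d$. For arbitrary $f\in\mathcal O$ and small real $\sigma,\tau$, set $\hat f=\iota\circ\pi_N\circ f$. Define $\N(f,\sigma,\tau)$ by applying $d\varpi(\hat f)$ to the inward derivatives of Step 2. This map is real analytic and satisfies (1) and (2). Assertion (3) follows from \eqref{per}. \qed

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{s4}

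We use the o-minimality and the analytic cell decomposition of the structure $\R_{\mathrm{an},\exp}$, due to van den Dries and Miller \cite{DM}, in the following form. Suppose that a subset of a Euclidean space is defined by finitely many equations and inequalities built from the field operations, the exponential function, and restrictions to compact boxes of functions analytic near those boxes. Then it is a finite union of connected analytic submanifolds, called cells.

\begin{proposition}\label{main}
In each of the classes \emph{(I)--(III)}, the maps of energy at most $\Lambda$ form finitely many deformation classes.
\end{proposition}

\begin{proof}
Suppose that the maps $\phi^k:\Sigma_k\to N$ have energy at most $\Lambda$ and lie in pairwise different deformation classes. Apply Proposition \ref{select} and Lemma \ref{noneck}. For each node $e$, let $B_e,\mathcal O_e,\N_e$ be given by Theorem \ref{neck} at the point $q_e$. We reach a contradiction in four steps.

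\medskip
\noindent\textbf{Step 1.} We decompose the surfaces. Let $S$ be the compact, possibly disconnected surface obtained from $\Sigma_0$ by removing all the disks $\{|z_e|<\delta\}$ and $\{|w_e|<\delta\}$. Let $\partial_eS$ be the pair of boundary circles at $e$.

Write $t_e=\delta^2e^{-T_e+\ii\theta_e}$. The substitution $z_e=\delta e^{-\zeta}$ identifies the $\delta$-neck with $C_{T_e}$, and its second end is attached to $S$ with a rotation by $\theta_e$. We absorb this rotation into the metric of $S$. To do so, pull the metric back by a shear $(x,y)\mapsto(x,y+\theta_e\beta(x))$ of the adjacent collar, where the cutoff function $\beta$ equals $1$ near $\partial S$.

We obtain smooth metrics $m_\gamma$ on $S$ which depend analytically on the finite dimensional parameter $\gamma=(s,\theta)$ and agree with a fixed flat product metric near $\partial S$. Let $\Sigma_{\gamma,\mathbf T}$, where $\mathbf T=(T_e)$, be the closed surface obtained by attaching the cylinders $C_{T_e}$ to $(S,m_\gamma)$ without rotation. Along a subsequence,
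\[
\Sigma_k=\Sigma_{\gamma^k,\mathbf T^k},\qquad \gamma^k\to\gamma^0,\qquad T^k_e\to\infty,\qquad \phi^k|_S\to\phi^0\ \text{ smoothly},
\]
where $\phi^0$ now denotes the limit map composed with the limiting shear.

Write $P=P_{\phi^0}$. As $\delta\to0$, the boundary values $f^0_e=\phi^0|_{\partial_eS}$ tend to $(q_e,q_e)$ in $C^3$. By Lemma \ref{noneck} and Theorem \ref{neck}(2), we can fix $\delta$ so small that the following hold. We have $f_e^0\in\mathcal O_e$. For large $k$, the map $\phi^k$ sends the neck at $e$ into $B_e$. Finally,
\begin{equation}\label{close}
\big\|P\,d_f\N_e(f^0_e,0,0)\xi+|\partial_y|\xi\big\|_{H^{3/2}}\le\|\xi\|_{H^{5/2}}\qquad\text{whenever }P\xi=\xi .
\end{equation}
Here the $H^s$ norms on circles are defined with the weights $(1+|j|)^s$.

\medskip
\noindent\textbf{Step 2.} We write the harmonic map equation as a boundary value problem on $S$. The maps $S\to N$ near $\phi^0$ in $H^3$ have the form $\phi=\pi_N(\phi^0+\xi)$, where $\xi$ is a small $H^3$ section of $(\phi^0)^*TN$. Let $\nu$ be the outward normal of $S$, and define
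\[
\mathcal F(\xi,\gamma,\bm\sigma,\bm\tau)=\Big(PP_\phi\Delta_{m_\gamma}\phi,\ \ \big(P\big[\partial_\nu\phi-\N_e(\phi|_{\partial_eS},\sigma_e,\tau_e)\big]\big)_e\Big).
\]
This is an analytic map into $H^1(S)\times H^{3/2}(\partial S)$, defined near $(0,\gamma^0,0,0)$. Indeed, $H^3(S)$ is a Banach algebra which acts on $H^1(S)$ by multiplication, and $\pi_N$ and $\N_e$ are analytic.

Suppose that
\begin{equation}\label{phys}
\sigma_e=1/T_e,\qquad \tau_e=T_ee^{-T_e}\qquad\text{for all }e .
\end{equation}
Extend $\phi$ to $\Sigma_{\gamma,\mathbf T}$ by the maps of Theorem \ref{neck}(1). Since $P$ is injective on $T_\phi N$, the equation $\mathcal F=0$ says that $\phi$ is harmonic on $S$ and that the extension is $C^1$ across $\partial S$. Equivalently, the extension is a smooth harmonic map on the closed surface.

By the uniqueness in Theorem \ref{neck}(1), each $\phi^k$ with $k$ large arises in this way from a zero of $\mathcal F$. These zeros converge to $(0,\gamma^0,0,0)$, which is therefore also a zero.

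\medskip
\noindent\textbf{Step 3.} We reduce to finite dimensions. Let $\mathcal L=(\mathcal L_1,\mathcal L_2)$ be the derivative of $\mathcal F$ in $\xi$ at this point. We claim that
\begin{equation}\label{apriori}
\|\xi\|_{H^3(S)}\le C\big(\|\mathcal L\xi\|+\|\xi\|_{H^2(S)}\big).
\end{equation}
Since $P\xi=\xi$, the difference $\mathcal L_1\xi-\Delta\xi$ is of first order in $\xi$, and $P\partial_\nu\xi-\partial_\nu\xi$ is of order zero. In particular, $\|\Delta\xi\|_{H^1}$ is bounded by the right side of \eqref{apriori}.

For a compactly supported function $v$ on the half cylinder $\{x\ge0\}$, the $j$-th Fourier coefficient of $(\partial_\nu-|\partial_y|)v$ on the boundary is $\int_0^\infty e^{-|j|x}(\Delta v)_j\,dx$. Applying this to $\xi$, cut off in the flat collars, gives
\[
\big\|\partial_\nu\xi-|\partial_y|\xi\big\|_{H^{3/2}(\partial S)}\le C\big(\|\Delta\xi\|_{H^1(S)}+\|\xi\|_{H^2(S)}\big).
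\]
Together with \eqref{close}, this yields
\[
2\big\||\partial_y|\xi\big\|_{H^{3/2}(\partial S)}\le\|\xi\|_{H^{5/2}(\partial S)}+C\big(\|\mathcal L\xi\|+\|\xi\|_{H^2(S)}\big).
\]
On $\partial S$ we have $\|\xi\|_{H^{5/2}}\le\||\partial_y|\xi\|_{H^{3/2}}+\|\xi\|_{H^{3/2}}$, so the first term on the right can be absorbed. The elliptic estimate for the Dirichlet problem now gives \eqref{apriori}.

Hence $\mathcal L$ has a finite dimensional kernel $\mathcal K$ and closed range. Project the equation $\mathcal F=0$ orthogonally onto this range. By the analytic implicit function theorem, the solutions of the projected equation near the base point are
\[
\xi=\xi(\kappa,\gamma,\bm\sigma,\bm\tau),\qquad\kappa\in\mathcal K,
\]
where $\xi(\cdot)$ is analytic and $\kappa$ is the orthogonal projection of $\xi$ onto $\mathcal K$. The full equation becomes the vanishing of one analytic function of $(\kappa,\gamma,\bm\sigma,\bm\tau)$, namely $\|\mathcal F\|^2$.

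\medskip
\noindent\textbf{Step 4.} We impose the condition which defines the class. In each case it is expressed by an analytic function $\mathcal Q(\kappa,\gamma,\bm\sigma,\bm\tau)\ge0$.

In class (I), let $\mathcal Q$ be the squared $L^2(S)$ norm of the trace-free part of $d\phi\cdot d\phi$ with respect to $m_\gamma$. The Hopf differential of a harmonic map is holomorphic. So it vanishes on $\Sigma_{\gamma,\mathbf T}$ if it vanishes on $S$.

In class (II), let $\mathcal Q$ be the squared $L^2(S)$ norm of $\bar\partial(\mathrm{pr}\circ\phi)$. The map $\mathrm{pr}\circ\phi$ is harmonic, hence real analytic in conformal coordinates. So it is holomorphic on $\Sigma_{\gamma,\mathbf T}$ if it is holomorphic on $S$.

In class (III), the first homology of $\Sigma_{\gamma,\mathbf T}$ is generated by finitely many cycles made of fixed arcs in $S$ and segments $[0,T_e]\times\{0\}$. Let $\mathcal Q$ be the sum of the squared norms of the periods of $\phi\times*d\phi$ over these cycles. The contributions of the arcs are analytic because $H^3(S)\subset C^1(S)$. For the segments we use the analytic functions of Theorem \ref{neck}(3).

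Now let $Z$ be the set of all $(\kappa,\gamma,\mathbf T)$ such that $(\kappa,\gamma)$ lies in a small closed box centered at $(0,\gamma^0)$, every $T_e$ exceeds a large constant, and
\[
\|\mathcal F\|^2+\mathcal Q=0\quad\text{after the substitution \eqref{phys}}.
\]
By the theorem of van den Dries and Miller, $Z$ is a finite union of cells. Every $\phi^k$ with $k$ large corresponds to a point of $Z$. So two of these maps correspond to points of the same cell, and we join the two points by a smooth path in that cell.

Identify the cylinders along the path by diffeomorphisms which are translations near the ends. We obtain a smooth family of metrics on a fixed closed surface, and a family of harmonic maps which is $C^1$ with values in $C^1$. By elliptic regularity, it is $C^1$ with values in $C^l$ for every $l$.

All these maps belong to the given class. In class (II) this holds because the holomorphic map $\mathrm{pr}\circ\phi$ has degree one along the whole path. Thus two of the maps $\phi^k$ lie in the same deformation class, which is a contradiction.
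\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The area of a weakly conformal map equals its energy. The theorem follows from Proposition \ref{main} and Lemma \ref{const} for class (I). A deformation of a nonconstant map contains no constant maps, since the energy does not change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Use class (II), with the given target as the fiber $N_0$ and with $\pi_1(M)$ acting through $\chi$. The total space is closed and locally isometric to a product, so it is locally symmetric. Equivariant harmonic maps correspond to harmonic sections, and the two energies differ by the area of $M$. A deformation in class (II) gives the path of harmonic sections $\phi\circ(\mathrm{pr}\circ\phi)^{-1}$, and a reparametrization does not change the section. The theorem follows from Proposition \ref{main} and Lemma \ref{const}.
\end{proof}

\section{The affine Toda system and surfaces of constant mean curvature}\label{s5}

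\begin{proof}[Proof of Theorem \ref{th3}]
(a) Let $l$ be a common multiple of the orders of $\chi$ around the points of $\mathcal S$. Take a meromorphic function on $M$ with a simple zero at each point of $\mathcal S$, and let $\hat M\to M$ be the Riemann surface of its $l$-th root. If $\mathcal S$ is empty, take $\hat M=M$. The pullback of $\chi$ is trivial around the points above $\mathcal S$, so it defines a homomorphism $\hat\chi$ on $\pi_1(\hat M)$.

Every member $\phi_i$ of the harmonic sequence is $\chi$-equivariant, and its energy is at most $\Lambda/4$ by \eqref{mass}. By the removal of singularities \cite{SU}, its pullback extends to a $\hat\chi$-equivariant harmonic map on the universal cover of $\hat M$, with bounded energy. By Theorem \ref{th2}, these maps have finitely many energies and lie in finitely many equivariant homotopy classes. The integral of $\phi_i^*\omega$ depends only on the homotopy class. Hence both quantities in \eqref{mass} take finitely many values, and so does $\rho_i$.

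(b) For $n\ge2$, the lines $\phi_{i-1}$ and $\phi_{i+1}$ are orthogonal, which means that $\phi_i$ is weakly conformal. So each $\phi_i$ is a minimal surface in $\mathbb{CP}^n$ of the given genus and of area at most $\Lambda/4$. We conclude as in (a), using Theorem \ref{th1}.
\end{proof}

\begin{rmk}
A solution of the affine $\mathbf C_n^{(1),t}$ system is a solution of the $\mathbf A_{2n-1}^{(1)}$ system with a reflection symmetry, see \cite{CNY}. Theorem \ref{th3} therefore applies to that system as well.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{th4}]
Let $X:\Sigma\to\R^3$ be such a surface, with the induced conformal structure. Orient it so that $\Delta X=2X_x\times X_y$, and let $\phi=X_x\times X_y/|X_x\times X_y|$ be its Gauss map. The Weingarten equations give \eqref{gauss}. Thus $\phi\times*d\phi$ is exact, so $\phi$ is harmonic and belongs to class (III). Since $\deg\phi=1-g$, formula \eqref{area} reads
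\[
E(\phi)=2\,\mathrm{Area}(X)+4\pi(g-1).
\]
The energy is therefore bounded. By Proposition \ref{main} and Lemma \ref{const} it takes finitely many values, and so does the area.
\end{proof}

\end{document}
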